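\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[english]{babel}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\fm{\mathfrak m}
\def\div{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\ez{\varepsilon}
\def\ls{\lesssim}
\def\la{\lessapprox}

\title{\sc Mixing estimates for planar $BV$ vector fields\\ beyond the square root of the logarithm
\footnotetext{\hspace{-0.35cm}
2020 \emph{Mathematics Subject Classification}. Primary 35Q49; Secondary 35F10, 76F25.
\endgraf
{\it Key words and phrases}. transport equation, $BV$ vector fields, mixing, regular Lagrangian flows}}
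\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $b$ be a divergence-free vector field on the two-dimensional torus, with $\cK=\int_0^T|Db_t|(\T^2)\,dt<\infty$. For every $\alpha<10/19$, we prove that the proportion of $\ez$-close pairs of points which the flow of $b$ separates to distance $\ez^{1/4}$ is at most
$$C_\alpha\,(1+\cK)\,|\log\ez|^{-\alpha}.$$
Solutions of the transport equation therefore have a logarithmic modulus of continuity in $L^1$, and mixing to scale $\ez$ costs at least $c\,|\log\ez|^\alpha$. The exponent $1$ conjectured by Bressan is known to fail, and the lower bound in the literature is the inverse of a tower of exponentials.
\end{abstract}

\section{Introduction}

\noindent
We study how fast small scales can be created by the transport equation
\begin{equation}\label{tran}
\begin{cases}
\dfrac{\partial u}{\partial t}+b\cdot\nabla u=0&(0,T)\times\T^2,\\
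u(0,\cdot)=u_0&\T^2.
\end{cases}
\end{equation}
Here $\T^2=\R^2/\Z^2$, $u_0\in L^\infty$, and $b\in L^1(0,T;BV)$ satisfies $\div b=0$. Solutions are bounded and are understood in the sense of distributions. The \emph{cost} of $b$ is
$$\cK=\int_0^T|Db(t,\cdot)|(\T^2)\,dt.$$
For smooth $b$ the solution is $u_0\circ X_t^{-1}$, where $X_t$ is the flow of $b$. DiPerna and Lions \cite{dl89} extended this description to Sobolev fields, and Ambrosio \cite{a04} to $BV$ fields. In our setting, \eqref{tran} has a unique solution, which is transported by an invertible measure preserving flow $X_t$, and $X_t$ is the limit in measure of the flows of the mollifications of $b$; see also \cite{ac14}. Clop, Jiang, Mateu and Orobitg \cite{cjmo} showed that well-posedness survives, in both classes, when the divergence is only subexponentially integrable. In the $BV$ case these results give no modulus of continuity for the solution or for the flow, even when $\div b=0$.\\
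\\
The standard test for such a quantitative theory is Bressan's problem \cite{b03}. Fix $\kappa\in(0,1/2)$ and let $A_0=\{0\le x_2<1/2\}$. One says that $b$ \emph{mixes to scale $\ez$} if both $X_T(A_0)$ and its complement fill at least a fraction $\kappa$ of every disc of radius $\ez$. Bressan conjectured that this forces $\cK\ge c|\log\ez|$. Crippa and De Lellis \cite{cdl08} proved the analogous bound with $\nabla b$ measured in $L^p$, $p>1$. It also holds with the local Hardy space \cite{hsss}, and for shear flows \cite{c23}. Recently, Bou-Rabee and Cooperman \cite{bc26} disproved the conjecture, by mixing at cost $O(|\log\ez|/\log|\log\ez|)$. In their construction a single shear is used at many scales. For general $BV$ fields, Huysmans and Said \cite{hs25} obtained a lower bound by quantifying Ambrosio's argument. It bounds $1/\ez$ by a tower of exponentials.\\
\\
Our goal is to show that the cost of mixing is at least a power of $|\log\ez|$, and that the power is larger than $1/2$. This follows from a regularity estimate for the flow.

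\begin{thm}\label{main}
Let $0<\alpha<10/19$. There is $C_\alpha$ such that, for every divergence-free $b\in L^1(0,T;BV(\T^2))$ and every $\ez\in(0,1/2)$,
$$\frac1{\ez^2}\Big|\Big\{(x,x')\in\T^2\times\T^2:\ |x-x'|<\ez,\ |X_T(x)-X_T(x')|>\ez^{1/4}\Big\}\Big|\le C_\alpha\,\frac{1+\cK}{|\log\ez|^{\alpha}}.$$
\end{thm}

\begin{coro}\label{modulus}
With $\alpha$ and $b$ as above, let $u$ solve \eqref{tran} with $u_0\in BV\cap L^\infty$. Then, for $t\in[0,T]$ and $\ez\in(0,1/2)$,
$$\fint_{|z|<\ez}\|u(t,\cdot+z)-u(t,\cdot)\|_{L^1}\,dz\le C_\alpha\big(\|u_0\|_{L^\infty}+|Du_0|(\T^2)\big)\frac{1+\cK}{|\log\ez|^\alpha}.$$
\end{coro}

\begin{coro}\label{mixing}
Let $0<\alpha<10/19$. If $b$ mixes to scale $\ez\le\ez_0(\alpha,\kappa)$, then
$$\cK\ge c_\alpha\,\kappa\,|\log\ez|^\alpha.$$
Moreover, for every nonzero $u_0\in BV\cap L^\infty$ there is $C=C(\alpha,u_0)$ such that $\|u(T,\cdot)\|_{H^{-1}}\ge\exp\big(-C(1+\cK)^{1/\alpha}\big)$.
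\end{coro}

\begin{rem}
The exponent $1/2$ is a natural barrier. Under the measure $|Db|$, the averages of the polar matrix $Db/|Db|$ at successive scales behave like a bounded martingale. Over $L$ scales the polar matrix may thus turn by $L^{-1/2}$ per scale, and one expects no larger gain from this orthogonality alone. In our proof, $\alpha=1/2$ is exactly the point at which the trivial bound on the strain stops being sufficient in Proposition \ref{erosion}.
\end{rem}

\begin{rem}
We do not determine the optimal exponent, and we do not expect it to be $10/19$. The proof uses both the dimension and the condition $\div b=0$.
\end{rem}

\noindent
The proof has three parts. First, we give a unit of \emph{fuel} to each particle of the set being mixed, and let the strain $|\nabla b|$ burn the nearest fuel at rate $|\nabla b|/\Lambda$, where $\Lambda=|\log\ez|^\alpha$. Little fuel is burnt. In a suitable range of scales, the strain in any region of space-time is then essentially bounded by $\Lambda$ times the fuel which visits the region. Second, at most scales $\nabla b$ is close to a positive multiple of a slowly varying matrix. This allows us to keep almost all the fuel out of a shrinking Lipschitz domain, which loses area mainly through the strain next to its boundary. Third, that strain needs fuel, and the fuel has to cross a boundary layer at each intermediate distance. These layers are disjoint, so the strain spent in one of them cannot be used again in another. This is the source of the gain over $1/2$.\\
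\\
Freezing the polar matrix is the central idea of \cite{a04}, which builds on Bouchut \cite{bo01}, and it was made quantitative in \cite{hs25}. Moving regions with a small flux through their boundary were used by Bianchini and Bonicatto \cite{bb20}. Discarding the trajectories along which an error has a large integral is as in \cite{cdl08}.\\
\\
Section \ref{sec-al} contains the lemmas on stream functions. In Section \ref{sec-loc} we introduce the fuel and localize the problem. The shrinking domain is built in Section \ref{sec-bar}, and Sections \ref{sec-fr} and \ref{sec-lay} show that it loses little area. Theorem \ref{main} and its corollaries are proved in Section \ref{sec-end}. We write $a\ls b$ for $a\le Cb$, with $C$ depending at most on $\alpha$, and $a\approx b$ for $a\ls b\ls a$. We fix an even mollifier $\eta\ge0$ supported in the unit disc, and $f_r$ is the spatial mollification of $f$ at scale $r$. Until Section \ref{sec-end}, $b$ is smooth, $\mu=|\nabla b|$ and $D_t=\partial_t+b\cdot\nabla$.

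\section{Aligned stream functions}\label{sec-al}

\noindent
For a symmetric $2\times2$ matrix $W$, let $|W|$ be its Euclidean norm, let $|W|_*$ be the sum of the absolute values of its eigenvalues, and set $\|W\|=|W|+|W|_*$. The dual unit ball of $\|\cdot\|$ is
$$\cM=\{M_1+M_2:\ |M_1|\le1,\ |M_2|_{\rm op}\le1\}.$$
A smooth function $\phi$ is \emph{aligned on $U$ with defect $m$} if there is a constant $M\in\cM$ such that
$$\|\nabla^2\phi\|-M:\nabla^2\phi\le m\qquad\text{on }U.$$
A divergence-free field is aligned if its stream function is.

\begin{lem}\label{coord}
Let $\phi$ be aligned with defect $m$, let $n_0$ be a unit vector, and let $c_0>0$. There are unit vectors $e,n$ and a sign $\iota$, depending only on $M,n_0,c_0$, with $|n-n_0|\le c_0$ and $|\det(e,n)|\ge1/C$, such that the following holds. In the coordinates $xe+yn$, after possibly changing the sign of $\phi$,
\begin{equation}\label{al}
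|\nabla^2\phi|\le C(\phi_{yy}+Cm),\qquad|\phi_{xy}|\le\theta\phi_{yy}+\frac{Cm}\theta,\qquad\iota\,\phi_{xx}\ge-Cm
\end{equation}
for all $\theta\in(0,1]$. The constant $C$ depends only on $c_0$.
\end{lem}

\begin{proof}
Write $W=\nabla^2\phi$ and $M=M_1+M_2$. Both $|W|-M_1:W$ and $|W|_*-M_2:W$ lie in $[0,m]$. The claims are trivial where $|W|\le Cm$, and this covers the case $|M_1|\le1/2$. Otherwise, choose $n$ near $n_0$ with $|M_1(n,n)|\ge c$, and assume $M_1(n,n)>0$ by changing signs. Choose $e$ with $M_1(e,n)=0$; then $|e\pm n|\ge c$. Since $\big|W-|W|M_1\big|^2\le2|W|m$, wherever $|W|\ge Cm$ we have
$$\phi_{yy}\ge c|W|/2,\qquad\phi_{xy}^2\le2|W|m.$$
This gives the first two inequalities. Let $\iota$ be a sign with $\iota\det M_2\ge0$. If $\iota\det W<0$, then $M_2:W\le|W|_{\rm op}$, so the smaller singular value of $W$ is at most $m$. Hence $\iota\det W\ge-|W|m$ always. The third inequality follows from $\phi_{xx}\phi_{yy}=\phi_{xy}^2+\det(e,n)^2\det W$.
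\end{proof}

\noindent
By \eqref{al}, $\phi_y$ is almost increasing along all directions of slope at least $\theta$:
\begin{equation}\label{mono}
(a\partial_x+\partial_y)\phi_y\ge c|\nabla^2\phi|-Cm/\theta^2\qquad\text{if }|a|\le1/\theta.
\end{equation}
We measure velocities by
$$v_\theta=|\phi_x|+\theta|\phi_y|.$$
Given $\theta\in(0,1]$ and $H>0$, write $z[\xi]=z+(H\xi_1/\theta,H\xi_2)$ and
\begin{equation}\label{riesz}
I(z)=\int_{|\xi|<1}\frac{m(z[\xi])}{|\xi|}\,d\xi,\qquad\bar I(z)=\int_{|\xi|<3}m(z[\xi])\,d\xi.
\end{equation}

\begin{lem}\label{spike}
If \eqref{al} holds on the ellipse $\{z[\xi]:|\xi|<1\}$, then
$$v_\theta(z)\ls\fint_{|\xi|<1}v_\theta(z[\xi])\,d\xi+\frac H\theta\,I(z).$$
Moreover, $\int(I-K\bar I)_+\ls K^{-1}\int m$ for every $K>0$ and every $0\le m\in L^1(\R^2)$.
\end{lem}

\begin{proof}
The function $\xi\mapsto H^{-2}\phi(z[\xi])$ satisfies the last two inequalities in \eqref{al} with defect $m/\theta^2$. We may therefore take $\theta=H=1$. Let $F$ be either $\phi_y$ or $\phi_y+\iota\phi_x$. Since $|\phi_{xy}|\le\phi_{yy}/2+Cm$, we have $(a\partial_x+\partial_y)F\ge-Cm$ for $0\le a\le1$. Integrating along the rays from $z$ in this sector and in the opposite one, we get $|F(z)|\ls\fint|F|+I(z)$. This proves the first claim.

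For the second, fix a unit square, and let $a$ be the mass of $m$ within distance $1$ of it. On the square $\bar I\ge a$, and $|\{I>t\}|\ls(a/t)^2$ because the Riesz potential maps $L^1(\R^2)$ to weak $L^2$ \cite[Chapter V]{st}. Integrate over $t>Ka$ and sum over the squares.
\end{proof}

\noindent
The next lemma provides alignment at most scales. With $\delta>0$, it also controls the variation of the matrix $M$ in time. Let $W$ be the Hessian of a local stream function of $b$. It is a periodic field, and $|W|=\mu$. Set
$$\cA_\delta(r)=\inf\Big\{\iint\|W_r-D_t\Xi\|:\ \Xi\in C_c^\infty((0,T)\times\T^2)\text{ symmetric},\ |\Xi|\le\delta\Big\},$$
so that $0\le\cA_\delta(r)\ls\cK$.

\begin{lem}\label{select}
Let $R\ge1$, $0\le\delta\le1/R$ and $r'\le r/R$. There are a measurable $M:(0,T)\times\T^2\to\cM$ and a smooth $\Xi$ with $|\Xi|\le\delta$ such that, if
$$G=W_{r'}-D_t\Xi,\qquad m=\|G\|-M_r:G+|G|/R\ \ge0,$$
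then
$$\iint m\le\cA_\delta(r')-\cA_\delta(r)+C(1+\cK)/R.$$
If $\delta>0$, then $D_tM$ is a measure of total mass $|D_tM|\ls\cK/\delta$.
\end{lem}

\begin{proof}
The number $\cA_\delta(r)$ is the $L^1$ distance from $W_r$ to a convex set. By the Hahn--Banach theorem, there is an $\cM$-valued $M$ with
$$\cA_\delta(r)=\iint M:W_r-\delta|D_tM|,$$
the last term being absent if $\delta=0$. This gives the bound on $|D_tM|$. The commutator $D_t(M_r)-(D_tM)_r$ has $L^1$ norm $\ls\cK$ (see \cite{dl89}), and $|\nabla M_r|\ls1/r$. Hence, for every admissible $\Xi$,
$$\iint M_r:(W_{r'}-D_t\Xi)\ge\cA_\delta(r)-C\cK\,(r'/r+\delta).$$
It remains to choose $\Xi$ with $\iint\|G\|\le\cA_\delta(r')+1/R$.
\end{proof}

\noindent
Thanks to the term $|G|/R$, we have $\|G\|-M_0:G\le m$ wherever $M_r$ is within $1/R$ of a constant matrix $M_0$.

\section{Localization}\label{sec-loc}

\noindent
We may assume that $1/2<\alpha<10/19$, that $L=|\log\ez|$ is large, and that $\cK\le L^\alpha$. We write $a\la b$ for $a\le C(\log L)^Cb$. Set
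$$\Lambda=L^\alpha,\qquad\nu=\Lambda/L,\qquad\gamma=\Lambda\nu,\qquad w=(\Lambda\gamma^{-10})^{1/18}=L^{(10-19\alpha)/18}.$$
Thus $w$ is a positive power of $L$; this is the only use of $\alpha<10/19$. Further, let
$$D=\lceil w^6\gamma^3\rceil,\qquad S_*=\Lambda w^{-4}\gamma^{-2},\qquad\Delta=w^{-5}\gamma^{-2}.$$
Then $D\ls\Lambda^{1/3}$, and
\begin{equation}\label{param}
w\Lambda(D\nu)^2\approx\Delta,\qquad D^2\nu\ls\Delta\le w^{-5},\qquad\Lambda\Delta=S_*/w,\qquad\Lambda\nu^2S_*=w^{-4}.
\end{equation}
Finally, let $R\in[L^{10},2L^{10})$ be a power of $2$, and
$$Q=R^{30},\qquad\delta_0=R^{-25},\qquad\sigma=R^{-D}.$$

\noindent
Fix a Borel set $A\subset\T^2$. The \emph{fuel} $f$ is defined by $f(0,\cdot)=1_A$ and
$$D_tf(x')=-\frac1\Lambda\int\mu(x)\,\pi(x,x')\,dx,\qquad\pi(x,x')=\frac{e^{-|x-x'|/\ez}f(x')}{e^{-1/\ez}+\int e^{-|x-x''|/\ez}f(x'')\,dx''}.$$
This is an ODE in $L^\infty$ for $f\circ X_t$, with a right-hand side which is Lipschitz on $\{0\le f\le1\}$ and is a bounded multiple of $f$. It has a global solution, which decreases along trajectories. Since $\int\pi\,dx'\le1$,
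\begin{equation}\label{burnt}
0\le f(T,\cdot)\le1_{X_T(A)},\qquad\int f(T,\cdot)\ge|A|-\cK/\Lambda.
\end{equation}

\noindent
For dyadic $r$, apply Lemma \ref{select} to the pair of scales $(Qr,r/Q)$. Call $m^r$ the defect obtained with $\delta=0$, and $\tilde m^r,M^r,G^r$ the objects obtained with $\delta=\delta_0$. For dyadic $s$, let $m^*$ be the defect for the pair $(Qs,\sigma s/Q)$ with $\delta=0$, and put
$$\mu^0(x)=\mu(x)\int_{\sigma s/R<|x-x'|\le20s}\pi(x,x')\,dx',\qquad\omega=\mu^0+m^*+\sum_{\sigma s\le r\le s}(m^r+\tilde m^r).$$
Let $s$ run through a geometric sequence of ratio $R^DQ^2$ in $[\ez^{3/4},\ez^{1/2}]$, with $\approx L/(D\log L)$ terms. The annuli defining $\mu^0$ are disjoint, and the bounds of Lemma \ref{select} telescope with multiplicity $O(\log Q)$. So the sum over $s$ of $\iint\omega$ is $\la1+\cK$. We fix $s$ such that
$$\iint\omega\la(1+\cK)D/L.$$

\noindent
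Let $Y_t$ be the flow of $b_s$. Given $o\in\T^2$, we use the moving coordinates $(x-Y_t(o))/s$, and we keep the same letters for all functions. Lengths and areas are now measured in these coordinates, and $B_a$ is the disc of radius $a$ about the origin. The new velocity satisfies $\int\eta\,b=0$ at all times. Since $Y_t$ preserves measure, Chebyshev's inequality shows that for all $o$ outside a set of measure $\ls(1+\cK)/\Lambda$,
\begin{equation}\label{good}
\int_0^T\!\!\int_{B_5}\mu\le\Lambda,\qquad\int_0^T\!\!\int_{B_5}\omega\la D\nu,\qquad\sum_{\sigma\le r\le1}|D_tM^r|\big((0,T)\times B_5\big)\le R^{26}.
\end{equation}
We call such points $o$ \emph{good}. The core of the paper is the following statement, written in the original coordinates.

\begin{prop}\label{local}
If $o$ is good and $\dist(o,A)>5s$, then $\int_{B(Y_T(o),s)}f(T,\cdot)<s^2/\Lambda$.
\end{prop}

\noindent
Until the end of Section \ref{sec-lay}, we fix such a point $o$ and suppose that the conclusion fails. Let $t_0$ be the last time at which $B(Y_t(o),5s)$ contains at most $\ez^3$ of fuel. A \emph{particle} is a trajectory $z(t)$ of $b$, and sets of particles are measured by their area in the moving coordinates. A particle is \emph{marked} if $z(t_0)\notin B_5$.

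\begin{lem}\label{fuel}
Let $E\subset[t_0,T]\times B_5$. Let $\cP$ contain every marked particle which, at some time $t$, is within $\sigma/R$ of the section $E_t$. Then
$$\iint_E\mu\la\Lambda|\cP|+D\nu.$$
\end{lem}

\begin{proof}
In the original coordinates, if $(t,x)\in E$, there is at least $\ez^3$ of fuel within $10s$ of $x$. As $s\ge\ez^{3/4}$, this gives $\int_{|x-x'|\le20s}\pi(x,x')\,dx'\ge1/2$. Therefore $\frac12\iint_E\mu$ is at most $\iint_E\mu^0$ plus $\Lambda$ times the fuel burnt within distance $\sigma s/R$ of the sections of $E$. After rescaling, that fuel is at most $|\cP|+\ez^3/s^2$, the last term accounting for the unmarked particles. We conclude by \eqref{good}.
\end{proof}

\section{A Lipschitz barrier}\label{sec-bar}

\noindent
In this section we build a decreasing family of domains $V_t$ which almost no marked particle enters. Each particle pushes the boundary with a cone. When a particle moves much faster than its surroundings, we make its cone narrower instead, and eventually we discard it.

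Let $I^r,\bar I^r$ be given by \eqref{riesz} for the function $m^r1_{B_5}$, with $\theta=1$ and $H=r$. Put $K=1/(wD\nu)$. With a large constant $C_*$, the \emph{exposure} of a marked particle is
$$a_z(t)=C_*\int_{t_0}^t\sum_{\sigma\le r\le1}\Big[1_{B_3}\Big((I^r-K\bar I^r)_++\frac{|b-b_{r/Q}|}r\Big)\Big](t',z(t'))\,dt'.$$
Let $\cD_0=\{z:a_z(T)\ge1\}$, and call the other marked particles \emph{regular}. By Lemma \ref{spike}, \eqref{good} and \eqref{param},
\begin{equation}\label{dust}
|\cD_0|\la D\nu/K+D\Lambda/Q\ls\Delta/\Lambda.
\end{equation}
Let $\lambda=100$. For a regular particle in $B_3$ and an angle $\vartheta$, let $d$ be the distance from $\vartheta$ to $\arg z(t)$, and define
$$F_z(t,\vartheta)=|z(t)|+\lambda(1+a_z(t))(d+\sigma)-3\lambda\sigma,\qquad\varrho(t,\vartheta)=\min\Big\{2,\inf_{t_0\le t'\le t}\inf_zF_z(t',\vartheta)\Big\}.$$
Then $\varrho(t_0,\cdot)=2$, and $\varrho$ is $2\lambda$-Lipschitz in $\vartheta$ and nonincreasing in $t$. Let $t_1$ be the first time at which $\min\varrho=3/2$, or $t_1=T$ if there is none. From now on all times belong to $[t_0,t_1]$. Since $b$ is smooth, $\varrho$ is Lipschitz in $t$ there. We set
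$$V_t=\{x:|x|<\varrho(t,\arg x)\},\qquad p(t,\vartheta)=\varrho(t,\vartheta)e^{i\vartheta}.$$
Regular particles stay at distance at least $c\sigma$ from $V_t$. So Lemma \ref{fuel} and \eqref{dust} give
\begin{equation}\label{dry}
\int\!\!\int_{V_t}\mu\la\Delta.
\end{equation}
Since $\int\eta\,b=0$, we have $\int_{B_{3/2}}|b|\ls\int_{B_{3/2}}\mu$. Integrating along radii, we deduce for $a\le1/4$ that
\begin{equation}\label{trace}
\int_{\dist(\cdot,\partial V_t)\le a}|b|\ls a\int_{B_5}\mu,\qquad\int_{V_t\cap\{\dist(\cdot,\partial V_t)\le a\}}|b|\ls a\int_{V_t}\mu.
\end{equation}

\begin{prop}\label{speed}
There is $\Sigma\ge0$ with $\iint\Sigma\,d\vartheta\,dt\la1/w$ such that
$$-\partial_t\varrho(t,\vartheta)\le\Sigma(t,\vartheta)+\frac C\sigma\int_{B(p(t,\vartheta),C\sigma)}\mu.$$
\end{prop}

\begin{proof}
{\bf Step 1.} The derivatives $\partial_tF_z$ are uniformly bounded below. It therefore suffices to bound $-\partial_tF_z(t,\vartheta)$ by the right-hand side whenever $\varrho\le F_z\le\varrho+\sigma$. In that situation choose a dyadic $r\in[\sigma,1]$ with $r\approx d+\sigma$; then $|z-p|\ls r$. The field $b_{r/Q}$ is aligned on $B(z,r)$ with defect $m^r$. For any small fixed $c>0$, Lemma \ref{spike} gives
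$$|b(z)|\ls\fint_{B(z,cr)}|b|+rI^r(z)+|b-b_{r/Q}|(z).$$
On the other hand, $-\partial_tF_z\le C|b(z)|-(d+\sigma)a_z'$. If $C_*$ is large, it follows that
\begin{equation}\label{Fz}
-\partial_tF_z\ls\fint_{B(z,cr)}|b|+K\sum_{\sigma\le r'\le1}\frac1{r'}\int_{B(p,Cr')\cap B_5}m^{r'}.
\end{equation}
The integral of the last term in $\vartheta$ and $t$ is $\la KD\nu=1/w$.\\
\\
{\bf Step 2.} Let $\Gamma$ be the cone with vertex $p$, axis pointing to the origin, length $1$ and half-aperture $1/(10\lambda)$. It lies in $V_t$, and $\dist(x,\partial V_t)\approx|x-p|$ on it. Hence
$$n(t,\vartheta)=\int_{V_t}\mu+\int_\Gamma\frac{\mu(x)}{|x-p|}\,dx\qquad\text{satisfies}\qquad\iint n\,d\vartheta\,dt\ls\int\!\!\int_{V_t}\mu\la\Delta.$$
By Poincar\'e's inequality along a chain of discs, $Cn$ bounds the average of $|b|$ on the disc of radius $ca$ centred on the axis of $\Gamma$ at depth $a\le1/2$. It also bounds $\int_{B_{3/2}}|b|$. If $d\le10\sigma$, one more application of Poincar\'e's inequality gives
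$$\fint_{B(z,cr)}|b|\ls n+\frac1\sigma\int_{B(p,C\sigma)}\mu,$$
as required.\\
\\
{\bf Step 3.} Suppose that $d>10\sigma$. Then $\varrho-|z|\ge\lambda d/2$, and $d\le1/\lambda$ because $|z|\ge3/2$. Consider the disc of radius $cd$ about $(\varrho-d)e^{i\vartheta}$ and the two discs of radius $c$ about $\pm ie^{i\vartheta}$. The convex hull of the three unit vectors pointing from $z$ to their centres contains a fixed neighbourhood of $0$.

The field $\hat b=b_{\sigma/Q}$ is aligned on $B_5$ with defect $m^*$. Let $\phi$ be its stream function, in the coordinates of Lemma \ref{coord}. If $c$ is small, one of the three discs, $U^+$, is seen from $B(z,cr)$ in upward directions with slope bounded below. Another one, $U^-$, is seen likewise in downward directions. For $x^\pm\in U^\pm$ and $x\in B(z,cr)$, we integrate \eqref{mono} along the broken line $[x^-,x]\cup[x,x^+]$ and get
$$|\hat b(x)-\hat b(x^-)|\le C\big(\phi_y(x^+)-\phi_y(x^-)\big)+C\int_{[x^-,x]\cup[x,x^+]}m^*.$$
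Now average over the three points, and replace $\hat b$ by $b$. This yields
$$\fint_{B(z,cr)}|b|\ls n+\int_{B_3}\frac{m^*+\mu/Q}{|x-p|+\sigma}\,dx.$$
The integral of the last term in $\vartheta$ and $t$ is $\la\log(1/\sigma)\,D\nu\la\Delta$. Together with \eqref{Fz}, this completes the proof.
\end{proof}

\section{Freezing the direction of the shear}\label{sec-fr}

\noindent
To estimate the strain near $\partial V_t$ we need very elongated test regions, whose direction must stay fixed in time. We obtain this by averaging $b$ over short time intervals.

Call $r=R^{-k}$, with $60\le k\le D-10$, a \emph{good scale} if $\iint_{B_5}\tilde m^r\la\nu$. By \eqref{good}, the constant can be chosen so that at most $D/10$ values of $k$ fail. Fix a good scale, and put
$$\rho=Rr,\qquad r_i=r/R^i\quad(i=1,2,3).$$
Let $\{\zeta_q\}_{q\in\rho\Z^2}$ be a smooth partition of unity at scale $\rho$, with $\zeta_q$ supported in $B(q,\rho)$. We say that $q$ is \emph{active} while $\dist(q,\partial V_t)\le2\rho$. Since $V_t$ decreases, this happens on a time interval. All the points used in connection with $q$ lie within $C\rho$ of it. We take $U_q=B(q,C_1\rho)$, with $C_1$ so large that they lie in $\frac12U_q$.

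\begin{lem}\label{steps}
The activity interval of each $q$ can be divided into \emph{periods}, with $\sum_q\rho^2\#\{\text{periods of }q\}\ls1$, and each period into finitely many \emph{steps} $[t_-,t_+]$, as follows. Each period has linear coordinates $(x,y)$ centred at $q$, of bounded distortion. Each step has a divergence-free field $B$ with stream function $\pm\phi$, a function $m\ge0$, and a function $\mathfrak e\ge0$ on particles. With $\sum$ denoting the sum over all $q$ and all steps:
\begin{enumerate}
\item[(a)] In $\frac12U_q$ we have $V_t=\{y<h_t(x)\}$, where $h_t$ is $C$-Lipschitz and changes by at most $r_3$ during a step. We write $h=h_{t_+}$.
\item[(b)] \eqref{al} holds in $\frac12U_q$, and $|\nabla^2\phi(z)|\ls\int_{t_-}^{t_+}\fint_{B(z,2r_3)}\mu$. If
$$\fm(x)=\int m(x,y)\,dy,\qquad N(x)=\sup_{h(x)-\rho\le y\le h(x)-r_2/8}|\nabla\phi(x,y)|,$$
then, with all integrals and suprema restricted to $\frac12U_q$,
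$$\sum\int\fm\,dx\la\nu,\qquad\sum\int N\,dx\la\Delta,\qquad\sum\int\sup_y|\nabla\phi|\,dx\ls\Lambda.$$
\item[(c)] $\sum\int\mathfrak e(z)\,dz\ls\Lambda r_3$. If $z$ meets $\frac12U_q$ during the step and $\mathfrak e(z)\le r$, then, writing $z_\pm=z(t_\pm)$,
$$\sup_{t_-\le t\le t_+}|z(t)-z_-|\le\mathfrak e(z)+r_3,\qquad|z_+-z_--B(z_-)|+\frac{|B(z_-)|^2}{r_3}\le\mathfrak e(z).$$
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Step 1: Periods.} Let $\bar M=(M^r)_{Qr}$. Then
$$\partial_t\bar M=(D_tM^r)_{Qr}-\div(bM^r)_{Qr}.$$
At each time, a disc of radius $Qr$ contains $O(Qr/\rho)$ active points. Let $\mathrm{Var}_q$ be the variation of $\bar M(\cdot,q)$ on the activity interval. By \eqref{good} and \eqref{trace},
$$\sum_q\rho^2\,\mathrm{Var}_q\ls\frac\rho{Qr}\,(R^{26}+\Lambda)\le\frac1R.$$
Also $|\nabla\bar M|\ls1/(Qr)$. So we can choose $1+O(R\,\mathrm{Var}_q)$ periods, on each of which $\bar M$ is a.e.\ within $1/R$ of a constant $M_0\in\cM$ in $U_q$. We take the coordinates that Lemma \ref{coord} assigns to $M_0$, with $n_0=q/|q|$ and $c_0$ small in terms of $\lambda$. In them $V_t$ is a Lipschitz subgraph.\\
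\\
{\bf Step 2: Steps.} Let $\tau=R^{-24}$. Divide each period into successive maximal intervals such that
$$\int_{t_-}^{t_+}\!\!\int_{U_q}\Big(\mu+\frac{|b|}\rho\Big)+|U_q\cap V_{t_-}\setminus V_{t_+}|\le\tau\rho^2.$$
By \eqref{trace}, $\sum\rho^2\ls\Lambda/\tau$. During a step the graph moves by $O(\sqrt\tau\rho)$, which gives (a). Put
$$b^\natural=(b_{r/Q})_{r_3},\qquad B=\int_{t_-}^{t_+}b^\natural\,dt.$$
Since $\rho/r_3=R^4$, we have on $\frac34U_q$
\begin{equation}\label{tiny}
\int_{t_-}^{t_+}\sup|b^\natural|\,dt\ls R^{-12}r_3,\qquad\int_{t_-}^{t_+}\sup|\nabla b^\natural|\,dt\ls R^{-16}.
\end{equation}
Similarly, $\int_{t_-}^{t_+}(D_t\Xi)_{r_3}\,dt=O(\delta_0)$ whenever $|\Xi|\le\delta_0$. So the Hessian of the stream function of $B$ is $\int_{t_-}^{t_+}(G^r)_{r_3}\,dt+O(\delta_0)$. By convexity of the norm, $B$ is aligned with matrix $M_0$ and defect
$$m=\int_{t_-}^{t_+}(\tilde m^r)_{r_3}\,dt+C\delta_0,$$
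which we set equal to zero outside $\frac12U_q$. Then $\sum\int m\la\nu+\delta_0\Lambda/\tau\ls\nu$.

On a vertical segment of length $\approx\rho$ we have $\sup|\nabla\phi|\ls\int(|\nabla^2\phi|+|\nabla\phi|/\rho)\,dy$. The $2r_3$-neighbourhoods of the segments defining $N$ lie in $V_t$ throughout the step. So the rest of (b) follows from \eqref{dry} and \eqref{trace}. Finally, let
$$\mathfrak e(z)=2\int_{t_-}^{t_+}\big(1_{U_q}|b-b^\natural|\big)(t,z(t))\,dt+C\tau r_3\,1_{U_q}(z_-).$$
The sum of the integrals of these functions is $\ls\Lambda r_3$ by incompressibility. The other bounds in (c) follow from the ODE for $z$ and \eqref{tiny}.
\end{proof}

\noindent
The next lemma expresses that the shear cannot pass through $V_t$: a point which lies lower than a nearby part of $V_t$ hardly moves. We write $\langle F\rangle_a(x)$ for the average of $F$ on $[x-a,x+a]$.

\begin{lem}\label{column}
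Let $0<\theta\le1$ and $|y-h(x)|\ls L^2r$. Then
\begin{equation}\label{free}
v_\theta(x,y)\ls N(x)+\frac{\fm(x)}\theta+\theta\int_{h(x)-r_2\le y'\le y}|\nabla^2\phi(x,y')|\,dy'.
\end{equation}
If moreover $y\le h(x')-H$, where $H\ge r_2/2$ and $|x-x'|\ls H/\theta\ls L^2r$, then
\begin{equation}\label{blocked}
v_\theta(x,y)\ls N(x)+\theta N(x')+\frac{\fm(x)+\langle\fm\rangle_{CH/\theta}(x)}\theta.
\end{equation}
\end{lem}

\begin{proof}
Integrate \eqref{al} upwards from the height $\min\{y,h(x)-r_2\}$, where $|\nabla\phi|\le N$. At $(x,y)$ we obtain $\phi_y\ge-N-C\fm$ and $|\phi_x|\le N+\theta(\phi_y+N)+C\fm/\theta$. Hence
$$v_\theta\ls N+\fm/\theta+\theta(\phi_y)_+,$$
which gives \eqref{free}. For \eqref{blocked}, choose $x''$ at distance $\approx H/\theta$ from both $x$ and $x'$. For $0<a<H/4$, follow the broken line through
$$(x,y),\qquad(x,y+a),\qquad(x'',y+a+H/4),\qquad(x',y+a+H/2).$$
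At its endpoint $\phi_y\le N(x')$. Using \eqref{mono} on each segment and averaging in $a$, we get
$$\phi_y(x,y)\le N(x')+C\fm(x)+C\theta^{-2}\langle\fm\rangle_{CH/\theta}(x).\qedhere$$
\end{proof}

\noindent
Below, $F^\sharp$ denotes $F$ plus the sum of $\langle F\rangle_a$ over dyadic $a\in[r_3,\rho]$. There are $O(\log L)$ terms, so
\begin{equation}\label{sharp}
\sum\int\fm^\sharp\,dx\la\nu,\qquad\sum\int N^\sharp\,dx\la\Delta.
\end{equation}

\section{The boundary layer}\label{sec-lay}

\noindent
In this section we prove Proposition \ref{local}. We first improve the trivial bound $S\le\Lambda$ for the strain near the barrier,
$$S(a)=\int_{t_0}^{t_1}\!\!\int_{\dist(\cdot,V_t)\le a}\mu.$$
The point is that slip along $\partial V_t$, however strong, does not bring fuel closer to $V_t$.

\begin{prop}\label{layer}
We have $S(R^{-\lceil D/2\rceil})\le S_*$.
\end{prop}

\begin{proof}
Let $\ell=S_*/(w\Lambda\nu)$, so that $1\le\ell\le L$ and $D\approx w\Lambda/\ell$. We claim that, for each good scale $r$, the set $\cP$ of regular particles which come within $2r_1$ of $V_t$ satisfies
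\begin{equation}\label{supply}
|\cP|\la\frac{S(\rho)-S(r_3)}\ell+\ell\nu+\Delta.
\end{equation}
{\bf Step 1: A test function.} In each step of Lemma \ref{steps}, define the upper envelope
$$g(x)=\max_{|x'-x|\le\rho}\big(h(x')-P(|x-x'|)\big),\qquad P(\xi)=\frac\xi\ell+\frac{\xi^2}{\ell^2r}.$$
It is $C$-Lipschitz, and $h\le g\le h+CL^2r$. If $x^*$ is a maximizer and $\xi=|x-x^*|$, then $\xi\ls\ell^2r$, and $|g'(x)|\le P'(\xi)$ for a.e.\ $x$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\Theta=\chi\Big(\frac{y-g(x)}r\Big),\qquad\Phi=\zeta_q\,\Theta_{r_1}.$$
Within a period, $\Phi$ decreases from one step to the next. Outside $V_{t_+}$ it is supported in a layer of area $\ls L^2r\rho$.

When a particle is within $2r_1$ of $V_t$, the current functions $\Phi$ add up to $1$ at its position. For each $q$, the value of $\Phi$ along the particle is bounded by the sum of its values at the starts of the periods and of its positive increments over the steps. By Lemma \ref{steps}(c) and Taylor's formula, the increment over a full step is at most $|B\cdot\nabla\Phi|(z_-)+C\mathfrak e(z)/r$. Over the last, unfinished step it is at most $C(\mathfrak e(z)+r_3)/r$, and only $O(1)$ points $q$ matter at a given moment.

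We integrate over $\cP$, remembering that regular particles stay outside $V_t$. The starts of the periods, the terms with $\mathfrak e$ and the terms with $\nabla\zeta_q$ contribute $O(L^3/R)$. So does $B\cdot\nabla\Theta_{r_1}-(B\cdot\nabla\Theta)_{r_1}$, whose $L^1$ norm is $\ls(r_1/r)\int|\nabla B|$. Therefore
\begin{equation}\label{flux}
|\cP|\ls\sum\int\zeta_q\,|(B\cdot\nabla\Theta)_{r_1}|+L^3/R.
\end{equation}
{\bf Step 2: The flux.} Let
$$J(x,a)=\frac d{dx}\phi(x,g(x)+a)=(\phi_x+g'\phi_y)(x,g(x)+a).$$
Up to a bounded constant factor, $B\cdot\nabla\Theta=r^{-1}\chi'(a/r)J(x,a)$, where $a=y-g(x)\in[r,2r]$. We split
\begin{equation}\label{split}
J(x,a)=\Psi'(x)+J(x,-r_2)+\big(J(x,a)-J(x,r_2)\big),\qquad\Psi=\phi(\cdot,g+r_2)-\phi(\cdot,g-r_2).
\end{equation}
The first term contains the slip along the boundary. Its contribution to $B\cdot\nabla\Theta$ is the divergence of $r^{-1}\chi'(a/r)\Psi\,(1,g')$. After mollification, this has $L^1$ norm $\ls r_1^{-1}\int|\Psi|\ls R^{-1}\int\sup_y|\nabla\phi|\,dx$. Its total contribution to \eqref{flux} is $O(\Lambda/R)$.

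For the second term take $\theta=\min\{1,P'(\xi)\}\ge1/\ell$ and $H=(P(\xi)+r_2)/2$, so that $\xi\ls H/\theta\ls L^2r$. We have $g(x)-r_2\le h(x')-H$ whenever $|x'-x^*|\le cH$. The average of $\theta N(x')$ over these $x'$ is $\ls\langle N\rangle_{CH/\theta}(x)$. Hence \eqref{blocked} gives
$$|J(x,-r_2)|\ls N^\sharp(x)+\ell\,\fm^\sharp(x).$$
If $P(\xi)\ge4r$, the same argument with $H=P(\xi)/4$ bounds $J(x,a)$ and $J(x,r_2)$. If $P(\xi)<4r$, then $|g'|\ls1/\ell$, and \eqref{al} gives
$$|J(x,a)-J(x,r_2)|\ls\frac1\ell\int_{g(x)+r_2}^{g(x)+2r}|\nabla^2\phi|\,dy+\ell\,\fm(x).$$
This integral only involves the values of $\mu$ at distance between $r_3$ and $\rho$ from $V_t$. Summing, and using \eqref{sharp}, we obtain \eqref{supply}.\\
\\
{\bf Step 3: Iteration.} By Lemma \ref{fuel}, \eqref{dust}, \eqref{supply} and \eqref{param},
$$S(r_3)\le S(r_1)\la\frac\Lambda\ell\big(S(\rho)-S(r_3)\big)+\frac{S_*}w.$$
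Suppose that the proposition is false. For good scales $r=R^{-k}$ with $k\le D/2-3$, the last term can then be absorbed, and
$$S(R^{1-k})\ge\Big(1+\frac\ell{\Lambda\sqrt w}\Big)S(R^{-k-3}).$$
Some residue class modulo $4$ contains at least $cD$ such values of $k$. Multiplying the inequalities, we get $\Lambda\ge e^{c\sqrt w}S_*$. This is impossible for large $L$.
\end{proof}

\noindent
We now use this bound to control the barrier. If the strain is $S$, a parabolic barrier of aspect ratio $wS$ hardly moves. By Lemma \ref{spike}, the amount of fuel which passes through it is quadratic in $S$. For $S\le S_*$ this fuel sustains much less strain than $S$, and the argument can be repeated.

\begin{prop}\label{erosion}
We have $|B_2\setminus V_{t_1}|\la1/w$.
\end{prop}

\begin{proof}
Fix a good scale $r=R^{-k}$ with $k\ge D/2+3$. By Proposition \ref{layer}, $S(\rho)\le S_*$. For $j\ge1$ put
$$\ell_j=S_*w^{2-j},\qquad d_j=rw^{-j},\qquad K_j=\frac1{w\ell_j\nu},$$
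and let $j_*$ be the last index with $\ell_j\ge1$. Then $j_*\ls1$, $d_{j_*}\ge r/L$ and $1/w\le\ell_{j_*+1}<1$.\\
\\
{\bf Step 1: The barriers.} Let $j\le j_*$. For each dyadic multiple $H$ of $d_j$ with $d_j\le H\le C\ell_j^2d_j$, set
$$\theta=\min\big\{1,\ \ell_j^{-1}\sqrt{H/d_j}\big\}.$$
In a given step, let $I^H,\bar I^H$ be as in \eqref{riesz}, with this $\theta$ and with height $H/10$. For each $q$ we define exposures $a_{z,j}$, which start at $0$ and increase in each step by
$$C_*\sum_H\theta^{-1}\big(I^H-K_j\bar I^H\big)_+(z_-)+\frac{w\,\mathfrak e(z)}{d_{j_*}}.$$
Let $\cD_j$ be the set of regular particles for which $a_{z,j}$ reaches $1$ for some $q$. Lemmas \ref{spike} and \ref{steps}, with \eqref{param}, give
\begin{equation}\label{dustj}
\Lambda|\cD_j|\la\Lambda\ell_j\nu/K_j+R^{-2}\ls w^2\Lambda\nu^2S_*\,\ell_j=\ell_{j+1}/w.
\end{equation}
At the endpoints of the steps, for regular particles $z=(x_z,y_z)\notin\cD_j$ in $\frac12U_q$, define
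$$F_{z,j}(x)=y_z+(1+a_{z,j})\Big(\frac{(x-x_z)^2}{\ell_j^2d_j}+d_j\Big)-3d_j,\qquad\bar h=\min\Big\{h_t,\ \min_{j\le j_*}\inf_zF_{z,j}\Big\}.$$
Regular particles lie above the Lipschitz graph of $h_t$. So $F_{z,j}(x)\le h_t(x)$ forces $z$ to be within $C\ell_j^2d_j$ of $(x,h_t(x))$. In particular $h_t-CL^2r\le\bar h\le h_t$. We compare $\int_{V_t}\zeta_q$ with $\int_{\{y<\bar h\}}\zeta_q$ at both ends of each period, and find
\begin{equation}\label{area}
|B_2\setminus V_{t_1}|\ls\sum\int_{|x|\ls\rho}(\bar h_--\bar h_+)_+\,dx+L^2/R,
\end{equation}
where $\bar h_\pm$ denotes $\bar h$ at time $t_\pm$.\\
\\
{\bf Step 2: The strain behind each barrier.} For $1\le j\le j_*+1$ and a given step, let $Z_j$ be the set of $(x',y')$ such that
$$h(x')-r_2\le y'\le\bar h_+(x)+Cd_j\qquad\text{for some $x$ with }|x|\ls\rho,\ |x-x'|\le C\ell_jd_j.$$
Let $Z_j^+$ be its $r_2$-neighbourhood. We claim that
\begin{equation}\label{behind}
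\sum\int_{t_-}^{t_+}\!\!\int_{Z_j^+}\mu\la\frac{\ell_j}w.
\end{equation}
These space-time sets have bounded overlap. For $j=1$ they lie within $\rho$ of $V_t$, and \eqref{behind} follows from $S(\rho)\le S_*=\ell_1/w$. Let $j\ge2$, and suppose that a regular particle $z\notin\cD_{j-1}$ comes within $2r_2$ of $Z_j$ during the step. Since $\mathfrak e(z)\le d_{j_*}/w\le d_j$, at time $t_+$ it is within $Cd_j$ of $Z_j$. For the corresponding $x$,
$$F_{z,j-1}(x)\le\bar h_+(x)+Cd_j+2(1+o(1))d_{j-1}-3d_{j-1}<\bar h_+(x),$$
which is absurd. So Lemma \ref{fuel} applies with $\cP=\cD_0\cup\cD_{j-1}$. Now \eqref{dust} and \eqref{dustj} give \eqref{behind}, because $\Delta\le w^{-5}\le\ell_j/w$.\\
\\
{\bf Step 3: Points where $\bar h_+=h$.} Here $\bar h_--\bar h_+\le h_{t_-}-h_{t_+}$. The integral of the right-hand side is comparable to the area of a subset of $Z_{j_*+1}$ which leaves $V_t$ during the step. By Proposition \ref{speed} and \eqref{behind}, the total of these areas is $\la1/w$.\\
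\\
{\bf Step 4: Points where $\bar h_+<h$.} Up to an arbitrarily small error, $\bar h_+(x)=F_{z,j}(x)$ for some $z$ and $j$. Round $(x-x_z)^2/(\ell_j^2d_j)+d_j$ down to a dyadic multiple $H$ of $d_j$, and take $\theta$ as in Step 1. Then $|x-x_z|\ls H/\theta$, and the derivative of $F_{z,j}(x)$ in $x_z$ is $O(\theta)$. The same particle competes at time $t_-$, so Lemma \ref{steps}(c) gives
$$\bar h_-(x)-\bar h_+(x)\le Cv_\theta(z_-)+C\mathfrak e(z)-H\big(a_{z,j}(t_+)-a_{z,j}(t_-)\big).$$
Let $E$ be the ellipse about $z_-$ with semiaxes $H/(10\theta)$ and $H/10$. Note that $H\bar I^H(z_-)\ls\langle\fm\rangle_{CH/\theta}(x)$. By Lemma \ref{spike} and the definition of the exposure, with $C_*$ large,
$$\bar h_-(x)-\bar h_+(x)\ls\fint_Ev_\theta+K_j\ell_j\,\fm^\sharp(x).$$
If $H\ge10d_j$, then $h(x)\ge y_z+H-3d_j$, so $E$ lies below the height $h(x)-H/2$. We apply \eqref{blocked} at the points of $E$, with $x$ in the role of $x'$, and get
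$$\fint_Ev_\theta\ls N^\sharp(x)+\ell_j\fm^\sharp(x).$$
If $H<10d_j$, then $\theta\approx1/\ell_j$ and $y_z\le\bar h_+(x)+3d_j$. In this case \eqref{free} gives
$$\fint_Ev_\theta\ls N^\sharp(x)+\ell_j\fm^\sharp(x)+\frac1{\ell_j}\Big\langle\int1_{Z_j}|\nabla^2\phi|\,dy\Big\rangle_{C\ell_jd_j}(x).$$
Since $K_j\ge1$, \eqref{sharp} and \eqref{behind} show that the contribution of all these points to \eqref{area} is
$$\la\sum_{j\le j_*}\Big(\Delta+K_j\ell_j\nu+\frac1w\Big)\ls\frac1w.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The function $\varrho(t_1,\cdot)$ is $2\lambda$-Lipschitz, so Proposition \ref{erosion} gives $\min\varrho(t_1,\cdot)>3/2$ for large $L$. Hence $t_1=T$, and at time $T$ the disc $B_1$ contains no regular particle. By \eqref{dust}, the fuel in it is at most $|\cD_0|+\ez^3/s^2\la\Delta/\Lambda$. This is less than $1/\Lambda$, contrary to our assumption.
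\end{proof}

\section{Regularity and mixing}\label{sec-end}

\noindent
We return to the original coordinates and prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Mollifying $b$ in space and time does not increase $\cK$, and the flows converge in measure. By Fatou's lemma we may assume that $b$ is smooth. By reversing time, it suffices to prove the estimate for $X_T^{-1}$.

Let $A$ be a Borel set, let $A'$ be its $5\sqrt\ez$-neighbourhood, and write $A_T=X_T(A)$ and $f=f(T,\cdot)$. Set
$$\cN=\Big\{x:\int_{B(x,s)}f\ge s^2/\Lambda\Big\}.$$
Since $Y_T$ preserves measure, Proposition \ref{local} gives $|\cN|\le|A'|+C(1+\cK)/\Lambda$. Let $k_\ez$ be the normalized indicator of the disc of radius $\ez$, and tile the torus by squares of side between $s/8$ and $s/4$. If a square is not contained in $\cN$, its $\ez$-neighbourhood carries at most $s^2/\Lambda$ of fuel. Hence
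$$\int_{\T^2\setminus\cN}(f+f*k_\ez)\ls1/\Lambda.$$
With \eqref{burnt}, this gives $|\cN\cap A_T|\ge|A|-C(1+\cK)/\Lambda$, and then
\begin{equation}\label{sets}
\int_{\T^2\setminus A_T}1_{A_T}*k_\ez\le|\cN\setminus A_T|+C\,\frac{1+\cK}\Lambda\le|A'\setminus A|+C\,\frac{1+\cK}\Lambda.
\end{equation}
Now tile the torus by squares of side between $\ez^{1/4}/4$ and $\ez^{1/4}/2$, and put each of them in $A$ independently with probability $1/2$. Then $|A'\setminus A|\ls\ez^{1/4}$. If $|X_T^{-1}(x)-X_T^{-1}(x')|>\ez^{1/4}$, the event $\{x\in A_T,\ x'\notin A_T\}$ has probability $1/4$. Taking expectations in \eqref{sets} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{modulus}]
Mollify $u_0$ at scale $\ez^{1/8}$. This changes the solution by at most $\ez^{1/8}|Du_0|(\T^2)$ in $L^1$. The new datum varies by at most $C\ez^{1/8}\|u_0\|_{L^\infty}$ between points at distance at most $\ez^{1/4}$. The remaining pairs are controlled by Theorem \ref{main}, applied to $X_t^{-1}$.
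\end{proof}

\begin{proof}[Proof of Corollary \ref{mixing}]
If $b$ mixes to scale $\ez$, then for $u_0=1_{A_0}$ and $t=T$ the left-hand side in Corollary \ref{modulus} is at least $\kappa$. This proves the first claim. For the second, write $u=u(T,\cdot)$. By conservation of the $L^2$ norm and Corollary \ref{modulus},
$$\|u_0\|_{L^2}^2=\int u\,(u-u_\ez)+\int u\,u_\ez\le C\,\frac{1+\cK}{|\log\ez|^\alpha}+\frac C\ez\,\|u\|_{H^{-1}},$$
with $C=C(\alpha,u_0)$. We conclude by taking $|\log\ez|$ to be a large multiple of $(1+\cK)^{1/\alpha}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{a04} L. Ambrosio, Transport equation and Cauchy problem for $BV$ vector fields, Invent. Math. 158 (2004), 227--260.

\bibitem{ac14} L. Ambrosio, G. Crippa, Continuity equations and ODE flows with non-smooth velocity, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014), 1191--1244.

\bibitem{bb20} S. Bianchini, P. Bonicatto, A uniqueness result for the decomposition of vector fields in $\R^d$, Invent. Math. 220 (2020), 255--393.

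\bibitem{bo01} F. Bouchut, Renormalized solutions to the Vlasov equation with coefficients of bounded variation, Arch. Ration. Mech. Anal. 157 (2001), 75--90.

\bibitem{bc26} A. Bou-Rabee, W. Cooperman, Superexponential mixing with shears and rotations, arXiv:2612.03858.

\bibitem{b03} A. Bressan, A lemma and a conjecture on the cost of rearrangements, Rend. Sem. Mat. Univ. Padova 110 (2003), 97--102.

\bibitem{cjmo} A. Clop, R. Jiang, J. Mateu, J. Orobitg, Linear transport equations for vector fields with subexponentially integrable divergence, arXiv:1502.05303.

\bibitem{c23} W. Cooperman, Exponential mixing by shear flows, SIAM J. Math. Anal. 55 (2023), 7513--7528.

\bibitem{cdl08} G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem{dl89} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

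\bibitem{hsss} M. Had\v zi\'c, A. Seeger, C. K. Smart, B. Street, Singular integrals and a problem on mixing flows, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 35 (2018), 921--943.

\bibitem{hs25} L. Huysmans, A. R. Said, Mixing estimates for passive scalar transport by $BV$ vector fields, arXiv:2504.03023.

\bibitem{st} E. M. Stein, Singular integrals and differentiability properties of functions, Princeton University Press, 1970.

\end{thebibliography}
\end{document}
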